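\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\di}{\operatorname{div}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OOO}{\mathcal{O}}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{problem}[subsection]{Problem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\numberwithin{equation}{subsection}

\begin{document}
\title[Good divisors on threefold conic bundles]
{On good divisors on threefold conic bundles:\\
the case of canonical singularities}
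\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\colon X\to S$ be a germ of a threefold conic bundle with canonical
singularities and arbitrary central fiber. If $S$ is non-singular, we prove
that either a general member of $|-K_X|$ is Du Val, or $X$ has a unique
non-Gorenstein point, its index $m$ is at most $6$, and $|-mK_X|$ is free.
Thus $|-nK_X|$ contains a good divisor for some $n\le 6$. Over an arbitrary
base surface we obtain a log canonical $n$-complement with $n\le 6$.
Both bounds are optimal, and both fail for log terminal $X$.
\end{abstract}

\maketitle

\section*{Introduction}
This paper is about pluri-anticanonical divisors near a fiber of a
contraction from a threefold to a surface. Varieties are algebraic over
$\CC$, and germs are considered up to \'etale neighborhoods.

\begin{definition}
A {\it conic bundle} $f\colon (X,C)\to (S,o)$ is a projective morphism from a
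normal threefold to a germ of a normal surface such that
\begin{enumerate}
\renewcommand\labelenumi{(\roman{enumi})}
\item all fibers are one-dimensional and $C=f^{-1}(o)_{\mathrm{red}}$;
\item $f_*\OOO_X=\OOO_S$;
\item $-K_X$ is $\QQ$-Cartier and $f$-ample.
\end{enumerate}
We call it terminal, canonical or klt if $X$ is so. A divisor
$F\in|-nK_X|$ is {\it good} if $(X,\frac1nF)$ is purely log terminal (plt).
If this pair is log canonical (lc), then $\frac1nF$ is an {\it $n$-complement}.
\end{definition}

For terminal $X$, Reid's general elephant conjecture predicts a good divisor
with $n=1$. We study the corresponding question for canonical $X$
(cf.\ \cite[Conjecture 0.2]{Pr97}).

\begin{problem}
Find the least $N$ such that every canonical conic bundle has a good divisor
in $|-nK_X|$ for some $n\le N$.
\end{problem}

Prokhorov \cite{Pr97} obtained $n\le 3$ when $X$ is terminal with one
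non-Gorenstein point, $S$ is non-singular and $C$ is irreducible. Still for
terminal $X$, Mori and Prokhorov obtained $n=1$ if $S$ is singular
\cite{MP1}, \cite{MP2}, if $C$ is irreducible \cite{MP3}, and if each
component of $C$ has at most one point of index $>2$ \cite{MP4}. These
proofs rest on the classification of terminal singularities and on the
methods of \cite{Mori}, \cite{KM92}. For canonical $X$ the number $N$ is finite
by B.~Chen's theorem on klt complements \cite{Chen} (see \cite{OAI} for bases
of any dimension), but its value is not determined there. For lc complements
on klt threefolds see \cite{Sh}, \cite{Pr99}, \cite{PS}, and the recent
preprint \cite{CLS}, where the bound is $66$.

In Theorem~\ref{main} we solve the problem over a non-singular base, with no
condition on $C$ or on the number of non-Gorenstein points. The answer is
$N=6$. The theorem also describes the germs on which $n=1$ fails. None of them
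is terminal, so as a by-product the general elephant conjecture holds for all
terminal conic bundles. Over a singular base we prove less: there is an
$n$-complement with $n\le 6$ (Theorem~\ref{singular}), but we do not show
that it can be chosen plt. By Theorem~\ref{examples} each $n\le 6$ is really
needed, and the results do not extend to klt conic bundles.

We do not use the classification of terminal singularities. Outside $C$ the
threefold is given by a ternary quadratic form, and a resultant bounds the
discrepancies of $X$ in terms of this form (Proposition~\ref{key}). The number
$6$ in Theorem~\ref{main} comes from Kawakita's index theorem \cite{Ka}.
The idea of treating an anticanonical divisor as a double cover of $S$ is
taken from \cite{Pr96}.

\section{Preliminary results}

\subsection{}
We identify a prime divisor $G$ over $X$ with its valuation, normalized to
have value group $\ZZ$. We write $a(G,B)$ for its {\it log} discrepancy with
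respect to $(X,B)$, and $a(G)=a(G,0)$. Thus $a(G,B)=a(G)-\ord_GB$. If
$F\in|-nK_X|$, then $n\,a(G,\frac1nF)$ is an integer. A point $P$ of a
canonical threefold is {\it crepant} if it is the center of a divisor $G$ with
$a(G)=1$. We put $S^\circ=S\setminus\{o\}$ and $X^\circ=X\setminus C$.

We use freely inversion of adjunction \cite[Theorem 4.9]{Ko}, and the fact
that under a crepant finite cover log discrepancies are multiplied by
ramification indices. We also need the next three results.

\begin{theorem}[{\cite[Theorem 1.1]{Ka}}]\label{index}
The index of a canonical threefold at a crepant point is at most $6$.
\end{theorem}

A klt conic bundle is {\it exceptional} if every lc pair $(X,B)$ with $B\ge0$
and $K_X+B\sim_\QQ0$ has at most one divisor of log discrepancy $0$.

\begin{theorem}[{\cite{Sh}, \cite{Pr99}, \cite[Theorem 3.1]{PS}}]\label{regular}
A non-exceptional klt conic bundle has an $n$-complement with
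$n\in\{1,2,3,4,6\}$.
\end{theorem}

\begin{theorem}[\cite{HJL}]\label{half}
Let $f$ be a canonical conic bundle. Suppose that a divisor $G$ over $X$
restricts on $\CC(S)$ to $\mu\xi$, where $\xi$ is a divisorial valuation
centered at $o$. Then $a(G)\ge\mu/2$.
\end{theorem}

To get this form of the statement, take a general $B\sim_\QQ-K_X$, so that
$(X,B)$ is canonical. Pull it back crepantly over a model of $S$ on which
$\xi$ is a curve, and apply \cite[Theorem 1.10]{HJL} at the generic point of
that curve.

\begin{lemma}\label{generation}
Let $f$ be a klt conic bundle. If a coherent sheaf $\mathcal F$ on $X$ is
generated by global sections outside a finite set, then it is generated by
global sections.
\end{lemma}
\begin{proof}
We may take $S$ affine. The subsheaf $\mathcal F'$ generated by global sections
is a quotient of some $\OOO_X^{\oplus l}$. Since $R^1f_*\OOO_X=0$ and the
fibers are one-dimensional, $H^1(\mathcal F')=0$. So the zero map
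$H^0(\mathcal F)\to H^0(\mathcal F/\mathcal F')$ is surjective. As
$\mathcal F/\mathcal F'$ has finite support, it vanishes.
\end{proof}

\begin{lemma}[cf.\ {\cite[Theorem 7]{Cu}}]\label{form}
Let $f$ be a canonical conic bundle over a non-singular germ with coordinates
$u,v$. Then $f_*\OOO_X(-K_X)$ is free of rank $3$. Any basis $x,y,z$ embeds
$X^\circ$ in $\PP^2\times S^\circ$ as the zero locus of a quadratic form
$q\in\OOO_S[x,y,z]$.
\end{lemma}
\begin{proof}
The direct image is reflexive because $C$ has codimension $2$. Hence it is
free, and its rank is $h^0(\PP^1,\OOO(2))=3$. Non-Gorenstein points of $X$ are
isolated, so we may assume that $X^\circ$ is Gorenstein. The morphism $f$ is
flat, since $X$ is Cohen--Macaulay, and
$R^1f_*\OOO_X=R^1f_*\OOO_X(-K_X)=0$. So a fiber over $S^\circ$ is a Gorenstein
curve with $h^0(\OOO)=1$, $h^1(\OOO)=0$ and $\omega^{-1}$ ample of degree $2$.
Such a curve is $\PP^1$, a pair of lines or a planar double line, and
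$\omega^{-1}$ embeds it as a conic. The equations of these conics form a line
bundle on $S^\circ$. It is trivial, and the coefficients of a generator extend
over $o$.
\end{proof}

\subsection{}
In this situation put $V=\CC x\oplus\CC y\oplus\CC z$. For $0\ne\ell\in V$ let
$D_\ell\in|-K_X|$ be its divisor, and let $d_\ell\in\OOO_S$ be the discriminant
of the restriction of $q$ to the line $\ell=0$. More precisely,
$\ell\mapsto d_\ell$ is the quadratic form adjugate to $q$. Its coefficients
are, up to constants, the $2\times2$ minors of $q$.

\begin{lemma}\label{double}
For general $\ell$ the curve $\{d_\ell=0\}\subset S$ is reduced. If for some
$\ell$ this curve is empty, smooth, or has a simple singularity at $o$, then
$D_\ell$ is Du Val and $(X,D_\ell)$ is plt.
\end{lemma}
\begin{proof}
Let $D'\to S$ be the double cover obtained by extracting a square root of
$d_\ell$. If the line $\ell=0$ is not a component of a fiber over $S^\circ$,
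then $D_\ell\simeq D'$ over $S^\circ$. This holds for general $\ell$, because
singular fibers form a family of dimension at most one. For general $\ell$
the surface $D_\ell\cap X^\circ$ is also normal, by Bertini's theorem. This
gives the first assertion.

In the second assertion $D'$ is Du Val. The curve $\{d_\ell=0\}$ is smooth in
$S^\circ$, so $q|_{\ell=0}$ does not vanish identically at any point of
$S^\circ$. Thus again $D_\ell\simeq D'$ over $S^\circ$. The normalization
$D^\nu$ of $D_\ell$ maps birationally onto $D'$. We have
$K_{D^\nu}+\Diff\sim0$, where $\Diff\ge0$ lies over $o$. Hence
$K_{D^\nu}+\Diff$ is the pull-back of $K_{D'}$. It follows that $\Diff=0$ and
$D^\nu$ is Du Val. By inversion of adjunction $(X,D_\ell)$ is plt, and so
$D_\ell=D^\nu$.
\end{proof}

\section{Invariants $e_1$ and $e_2$ of the quadratic form}
In this section $f$ is a canonical conic bundle over a non-singular germ.

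\subsection{}\label{setup}
Fix a divisorial valuation $\xi$ of $\CC(S)$ centered at $o$, and let $A$ be
its log discrepancy on $S$. Write
$$
q=\alpha x^2+2\beta(y,z)x+\gamma(y,z),\qquad
\delta(y,z)=\beta^2-\alpha\gamma,
$$
and assume that $\alpha\ne0$. For a polynomial over $\OOO_S$ we denote by
$\xi(\cdot)$ the least value of $\xi$ on its coefficients. This defines the
Gauss extension $\eta$ of $\xi$ to $\CC(S)(z/y)$.

The field $\CC(X)$ is obtained from $\CC(S)(z/y)$ by adjoining
$\sqrt{\delta(1,z/y)}$. Let $G_i$ be the divisors over $X$ lying over $\eta$;
there are one or two of them. Let $r$ be their ramification index and $f_i$
their residue degrees. Then $r\sum f_i=2$. Moreover $r=1$ if $\xi(\delta)$ is
even, and $r=2$ if it is odd. Let $\mathcal P\subset|-K_X|$ be the pencil
spanned by $y,z$.

\begin{lemma}\label{gauss}
\textup{(i)} For every $D\in\mathcal P$ we have
$a(G_i,D)=r\bigl(A-\frac12\xi(\delta)\bigr)$.

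\textup{(ii)} If a divisor $G$ over $X$ restricts to $\mu\xi$, then
$a(G,D)\ge\mu\bigl(A-\frac12\xi(\delta)\bigr)$ for general $D\in\mathcal P$.
\end{lemma}
\begin{proof}
By the residue formula, in the chart $y=1$ a rational $3$-form with divisor
$-D_y$ is
$$
\frac{du\wedge dv\wedge dz}{\partial q/\partial x}
=\frac{du\wedge dv\wedge dz}{2\sqrt{\delta(1,z)}}.
$$
So $(X,D)$ is crepant over $(S\times\PP^1,\frac12\{\delta=0\}+S\times\{c\})$,
where $c\in\PP^1$ corresponds to $D$. Take a smooth model $\widetilde S$ on
which $\xi$ is a curve $\Xi$. Over the generic point of $\Xi$ the crepant
boundary on $\widetilde S\times\PP^1$ is
$$
\bigl(1-A+\tfrac12\xi(\delta)\bigr)\,\Xi\times\PP^1+\tfrac12\Delta
+\widetilde S\times\{c\},
$$
where $\Delta$ is horizontal of degree $2$ on the fibers. This gives (i).
The boundary $\Xi\times\PP^1+\frac12\Delta$ is lc over the generic point of
$\Xi$ by inversion of adjunction. For general $c$ the center of $G$ is not
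contained in $\widetilde S\times\{c\}$. This gives (ii).
\end{proof}

\begin{proposition}\label{key}
In the notation of \textup{\ref{setup}},
$$
\sum f_i\,a(G_i)\le 2A-\xi(\delta)+\xi(\alpha).
$$
If equality holds, then a general member of $\mathcal P$ contains no component
of~$C$.
\end{proposition}
\begin{proof}
Put $m_i=\ord_{G_i}D_y$. By Lemma~\ref{gauss}(i) the inequality is equivalent
to $\sum f_im_i\le\xi(\alpha)$.

Choose $n$ such that $-nK_X$ is very ample, and a general section $\sigma$ of
it. Then $\di\sigma$ contains no component of $C$ and no center of a $G_i$.
Hence $G_i(\sigma/y^n)=-nm_i$. For the norm $\mathrm N$ from $\CC(X)$ to
$\CC(S)(z/y)$ we get
$$
\eta\bigl(\mathrm N(\sigma/y^n)\bigr)=-n\sum f_im_i .
$$
Locally on $S^\circ$ the section $\sigma$ is given by a form $g(x,y,z)$ of
degree $n$ with regular coefficients. The resultant of $q$ and $g$ with respect
to $x$, taken with formal degrees $2$ and $n$, equals
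$$
R(y,z)=y^{2n}\alpha^n\,\mathrm N(\sigma/y^n).
$$
The right side does not depend on $g$. So $R$ is a binary form whose
coefficients are regular on $S^\circ$, and therefore on $S$. Thus
$$
0\le\xi(R)=n\Bigl(\xi(\alpha)-\sum f_im_i\Bigr).
$$

If equality holds, some coefficient of $R$ is a unit. Then $R(1,c)$ is a unit
for general $c\in\CC$. So the divisors $\di\sigma$ and $D=\{z=cy\}$ do not meet
in $X^\circ$ near $C$. Their intersection is therefore contained in the finite
set $C\cap\di\sigma$. Since $\di\sigma$ is Cartier and $D$ is a surface, it
is empty. But $\di\sigma$ is ample and meets every component of $C$. Hence $D$
contains none of them.
\end{proof}

\begin{definition}\label{ee}
Let $e_1=e_1(\xi)$ be the least value of $\xi$ on the coefficients of $q$.
Define $e_2=e_2(\xi)$ so that $e_1+e_2$ is its least value on the $2\times2$
minors of $q$. Clearly $0\le e_1\le e_2$.
\end{definition}

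\subsection{}
Choose the basis $x,y,z$ of $V$ general with respect to $\xi$. Then
$\xi(\alpha)=e_1$ and $\xi(\delta)=e_1+e_2$. The equation $q/\alpha=0$ shows
that $G_i(x/y)\ge0$. So Lemma~\ref{gauss}(i) gives
\begin{equation}\label{all}
a(G_i,D)\le r\Bigl(A-\frac{e_1+e_2}2\Bigr)\qquad\text{for all } D\in|-K_X|,
\end{equation}
and Proposition~\ref{key} becomes
\begin{equation}\label{ineq}
\sum f_i\,a(G_i)\le2A-e_2 .
\end{equation}
Since $a(G_i)\ge1$, we obtain the following.

\begin{corollary}\label{bound}
We have $e_2\le2A-2$ if $e_1+e_2$ is even, and $e_2\le2A-1$ if it is odd.
In the case of equality $a(G_i)=1$, and $D_\ell$ contains no component of $C$
for general $\ell\in V$. \qed
\end{corollary}

\section{The main result}

\begin{theorem}\label{main}
Let $f\colon(X,C)\to(S,o)$ be a canonical conic bundle with $(S,o)$
non-singular. Then exactly one of the following holds.
\begin{enumerate}
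\renewcommand\labelenumi{\textup{(\roman{enumi})}}
\item A general member of $|-K_X|$ is a normal surface with Du Val
singularities.
\item $X$ has exactly one non-Gorenstein point $P$. This point is crepant, its
index $m$ satisfies $2\le m\le6$, and $|-mK_X|$ is free. All components of $C$
pass through $P$, and a general member of $|-K_X|$ meets $C$ only at~$P$.
\end{enumerate}
In particular, for some $n\le6$ a general $F\in|-nK_X|$ is good, and the pair
$(X,\frac1nF)$ is even canonical.
\end{theorem}

\begin{lemma}\label{table}
Suppose that $D_\ell$ is not Du Val for general $\ell\in V$. Then in suitable
coordinates $u,v$ there is a monomial valuation $\xi$ as in the table below.
$$
\begin{array}{c|c|c}
(\xi(u),\xi(v))&A&(e_1,e_2)\\
\hline
(1,1)&2&(2,2)\ \text{or}\ (2,3)\\
(2,1)&3&(2,4)\ \text{or}\ (2,5)
\end{array}
$$
\end{lemma}
\begin{proof}
By Lemma~\ref{double} the curve $\{d_\ell=0\}$ is reduced and its singularity
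at $o$ is not simple. So either its multiplicity is at least $4$, or it has a
triple point whose blow-up again has a triple point \cite[II.8]{BHPV}.

In the first case take $\xi=\ord_o$. Then $A=2$ and $e_1+e_2\ge4$. By
Corollary~\ref{bound}, $e_2\le2$ if this sum is even and $e_2\le3$ if it is
odd. Since $e_1\le e_2$, we get the first row.

In the second case the cubic term of $d_\ell$ is, for general $\ell$, the cube
of a linear form in $u,v$. This term is quadratic in $\ell$. By unique
factorization in the ring of polynomials in $\ell,u,v$, the linear form does
not depend on $\ell$ up to a scalar. We may assume that it is $u$. Let $\xi$
have weights $(2,1)$. The condition on the blow-up means that
$\xi(d_\ell)\ge6$, that is, $e_1+e_2\ge6$. Some coefficient of $q$ has
multiplicity at most $1$, because $d_\ell$ has multiplicity $3$. Hence
$e_1\le2$. By Corollary~\ref{bound}, $e_2\le4$ if $e_1+e_2$ is even and
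$e_2\le5$ if it is odd. This gives the second row.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Suppose that (i) fails, and take $\xi$ from Lemma~\ref{table}. In all four
cases equality holds in Corollary~\ref{bound}. So $a(G_1)=1$, and a general
$D=D_\ell$ is finite over $S$. Its normalization is the double cover $D'$ from
the proof of Lemma~\ref{double}. As $d_\ell(o)=0$, this cover has one point
over $o$. Hence $D\cap C$ is a single point $P$. Since $D$ is ample, every
component of $C$ contains $P$.

The section $\ell$ generates $\OOO_X(-K_X)$ along $C\setminus\{P\}$. So outside
$P$ the threefold $X$ is Gorenstein and $|-K_X|$ is free. In all four cases
$e_1+e_2\ge2A$. By \eqref{all} every member of $|-K_X|$ then contains the
center of $G_1$. Therefore this center is $P$. Thus $P$ is crepant and is a
base point of $|-K_X|$.

By Lemma~\ref{generation} the sheaves $\OOO_X(-nK_X)$, $n\ge1$, are generated
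by global sections. As $P$ is a base point of $|-K_X|$, its index $m$ is at
least $2$. For the same reason $|-mK_X|$ is free. By Theorem~\ref{index},
$m\le6$. This proves (ii).

If $D\in|-K_X|$ is Du Val, then $(X,D)$ is plt by inversion of adjunction. It is
canonical because $K_X+D$ is Cartier. In case (ii) this is impossible, since
every member of $|-K_X|$ contains the crepant point $P$. So the two cases
exclude each other. Finally, in case (ii) the pair $(X,F)$ is canonical for a
general member $F$ of the free system $|-mK_X|$. Hence $(X,\frac1mF)$ is
canonical and klt. \qed

\medskip
A terminal threefold has no crepant points. Together with \cite{MP1} and
\cite{MP2}, which treat singular bases, the theorem gives the following.

\begin{corollary}
On every terminal conic bundle a general member of $|-K_X|$ is Du Val. \qed
\end{corollary}

\section{The case of singular base surface}

\begin{theorem}\label{singular}
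Every canonical conic bundle $f\colon(X,C)\to(S,o)$ has an $n$-complement with
$n\le6$.
\end{theorem}

\subsection{}
The proof occupies this section. By Theorem~\ref{regular} we may assume that
$f$ is exceptional. The germ $(S,o)$ is klt \cite[Theorem 0.2]{Am}. So
$S=S'/\Gamma$, where $(S',o')$ is non-singular and the finite group $\Gamma$
acts freely outside $o'$. We choose coordinates $u,v$ on $S'$ so that $\Gamma$
acts linearly on $U=\CC u\oplus\CC v$.

Let $X'$ be the normalization of $X\times_SS'$. The cover $X'\to X$ is \'etale
outside $C$. Hence $X'\to S'$ is a canonical conic bundle, and
$H^0(X,-nK_X)=H^0(X',-nK_{X'})^\Gamma$. We use the notation $V,q,d_\ell$ for
$X'$. We may take $V$ to be $\Gamma$-stable and $q$ to be semi-invariant.

\begin{lemma}\label{central}
There is a $\Gamma$-invariant divisor $E'$ over $X'$, lying over $o'$, with the
following property. Let $B'\sim_\QQ-K_{X'}$ be effective and
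$\Gamma$-invariant, and let $a(E',B')\ge0$. Then $(X',B')$ is lc and
$\lfloor B'\rfloor=0$.
\end{lemma}
\begin{proof}
The argument follows \cite[\S2]{PS}. Let $H$ be the pull-back to $X$ of a sum
of many general hyperplane sections through $o$, and let $c$ be the lc
threshold of $H$. All lc places of $(X,cH)$ lie over $o$. Add a general
$B_0\sim_\QQ-K_X$. By exceptionality $(X,cH+B_0)$ has a single lc place $E$,
and so does $(X,cH)$.

The lc places of the pull-back of $(X,cH)$ to $X'$ are the finitely many
divisors above $E$. On a log resolution they are disjoint, for otherwise there
would be infinitely many lc places. By the connectedness theorem
\cite[Theorem 17.4]{Ut} there is only one. We call it $E'$.

The divisor $B'$ is the pull-back of some $B\sim_\QQ-K_X$ with $a(E,B)\ge0$.
After adding a multiple of $H$ we may assume that $a(E,B)=0$. Then $E$ has log
discrepancy $0$ for all the boundaries $(1-t)(cH+B_0)+tB$. Suppose that another
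divisor has non-positive log discrepancy for $t=1$. Then for some rational
$t\in(0,1]$ we get an lc pair with two lc places, which is impossible. As $E$ is
not a divisor on $X$, both assertions follow.
\end{proof}

\subsection{}\label{weights}
For $0\ne\sigma\in H^0(X',-nK_{X'})$ put
$$
\wt(\sigma)=n\,a(E')-\ord_{E'}(\di\sigma)=n\,a(E',\tfrac1n\di\sigma).
$$
Lemma~\ref{central} has two consequences:
\begin{enumerate}
\renewcommand\labelenumi{(\alph{enumi})}
\item an invariant section $\sigma$ with $\wt(\sigma)\ge0$ gives an
$n$-complement on $X$;
\item every semi-invariant section of $-K_{X'}$ has negative weight.
\end{enumerate}
By (b) and Lemma~\ref{double} we also have:
\begin{enumerate}
\item[(c)] if $\ell\in V$ is semi-invariant, then $d_\ell$ is not a unit.
\end{enumerate}

\subsection{Case where all weights on $V$ are negative}
Then $X'$ is as in Theorem~\ref{main}(ii), and the center of $E'$ is the unique
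base point $P'$ of $|-K_{X'}|$. This point is $\Gamma$-fixed and crepant. Its
image $P\in X$ is crepant too, because log discrepancies do not increase on
passing to the quotient. By Theorem~\ref{index} the index $m$ of $P$ is at
most $6$.

The divisor $-mK_{X'}$ is Cartier, and it is free by Lemma~\ref{generation}.
It has an invariant local generator at $P'$. Averaging a suitable section, we
get an invariant section which does not vanish at $P'$. Its weight is positive,
and we conclude by \ref{weights}(a).

\subsection{}
From now on some element of $V$ has non-negative weight. The elements of
negative weight, together with $0$, form a submodule of $V$. Let $W\ne0$ be a
complementary submodule. By \ref{weights}(b) it is irreducible of dimension $2$
or $3$. So all its non-zero elements have the same weight $w\ge0$, and this is
the largest weight on $V$. If $\dim W=2$, we take a basis $y,z$ of $W$ and a
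semi-invariant $x$.

The linear system $W$ maps $E'$ onto an irreducible invariant subvariety of
$\PP^{\dim W-1}$. It is not a point, since $W$ is irreducible. An element of
$\Sym^nW$ which does not vanish on this subvariety has weight $nw\ge0$.

The group $\Gamma$ is not abelian, so $U$ is irreducible. Hence $E'$ restricts
on $\CC(S')$ to a multiple $\mu\ord_{o'}$, because any other divisorial
valuation centered at $o'$ determines a tangent direction. Below $e_1,e_2$
refer to $\ord_{o'}$. Also $|\Gamma|$ is even, and the only possible involution
in $\Gamma$ is $-1$. So the subgroup of scalars in $\Gamma$ has even
order~$\nu$.

\subsection{Case $\nu\ge4$}
By \eqref{ineq} one of the divisors $G_i$ over $X'$ satisfies
$a(G_i)/r\le2-e_2/2$. The valuation $\ord_{o'}$ has ramification index $\nu$
over $\CC(S)$. Theorem~\ref{half}, applied to the restriction of $G_i$ to
$\CC(X)$, gives $(2-e_2/2)/\nu\ge1/2$. Hence $e_1=e_2=0$, and $q(o')$ has rank
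at least~$2$.

If $\dim W=3$, then $q(o')$ is non-degenerate by irreducibility. So $X'$ is the
smooth conic bundle $\{q=0\}$, as both varieties are anticanonical models of
$X'^\circ$. By Schur's lemma the scalars fix its central fiber pointwise. The
blow-up of this fiber then gives a divisor over $X$ with log discrepancy at most
$2/\nu<1$, a contradiction.

If $\dim W=2$, then $q(o')=cx^2+q_0(y,z)$. The form $q_0$ is non-zero and
semi-invariant, hence non-degenerate. So $d_x$ is a unit, contrary to
\ref{weights}(c).

\subsection{Case $\nu=2$}
By the classification of quotient singularities \cite{Br}, now
$\Gamma\subset SL_2(\CC)$.

If $\dim W=3$, the image of $\Gamma$ in $GL(W)$ lies in a reflection group of
type $B_3$ or $H_3$. This group has two invariants without a common factor, of
degrees $2,4$ or $2,6$. One of them does not vanish on the image of $E'$, and
we conclude by \ref{weights}(a).

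If $\dim W=2$, any non-zero invariant in $\Sym^nW$ with $1\le n\le6$ is enough.
There is one of degree $4$ for binary dihedral $\Gamma$. There is one of degree
$6$ for binary tetrahedral $\Gamma$, since $W$ is then a twist of $U$ by a
character of order dividing $3$. There is one of degree $2$ if $\Gamma$ is
binary octahedral and acts on $W$ through the symmetric group on three letters.
One subcase remains.

\subsubsection{Subcase: $\Gamma$ is binary octahedral or binary icosahedral,
and $W$ is faithful of dimension $2$}
In the octahedral case $W$ is $U$ or its twist by the sign character. In the
icosahedral case $W$ is $U$ or its Galois conjugate. Whenever $W$ is a twist of
$U$, we let $y,z$ correspond to $u,v$. Then $\lambda=uz-vy$ is semi-invariant.

Put $e=e_1+e_2$. The average of the $\Gamma$-translates of $D_y$ is lc by
Lemma~\ref{central}. So $e\le4$ by \eqref{all}. The terms of degree $e$ in
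$u,v$ of the form $\ell\mapsto d_\ell$ give a non-zero semi-invariant in
$\Sym^eU\otimes\Sym^2V^\vee$. The module $\Sym^2V$ is a sum of irreducible
modules of dimensions $3$, $2$, $1$. The module $\Sym^eU$ is irreducible for
$e\le3$, and in the icosahedral case also for $e=4$. So $e\ne3$, and $e=4$ can
occur only in the octahedral case.

Suppose that $e=4$. Then $e_1=e_2=2$ by Corollary~\ref{bound}. So the terms of
degree $2$ in $u,v$ of $q$ form a quadratic form of rank at least $2$ over
$\CC(u,v)$. But up to a scalar the only semi-invariant in
$\Sym^2U\otimes\Sym^2V$ is $\lambda^2$, which has rank $1$. Thus $e\neq4$.
If $e=0$, then $d_x$ is a unit, contrary to \ref{weights}(c).

Hence $e$ is $1$ or $2$. In the icosahedral case this gives $W\simeq U$ or
$\Sym^2W\simeq\Sym^2U$, so $W\simeq U$. Thus $\lambda$ is defined in both cases.
By Lemma~\ref{gauss}(ii), applied to a general basis,
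$$
w\ge\mu(2-e/2)\ge\mu .
$$
The sections $uz$ and $vy$ have weight $w-\mu\ge0$, while $\wt(\lambda)<0$ by
\ref{weights}(b). Therefore $z/y=v/u$ on $E'$.

Let $g(u,v)$ be the invariant binary form of degree $8$ (octahedral case) or
$12$ (icosahedral case). Let $\sigma$ be its polarization of degree $6$ in
$y,z$. It has degree $j=2$ or $j=6$ in $u,v$. It is an invariant section of
$-6K_{X'}$, as the sign character has order $2$. The function $\sigma/(u^jy^6)$
restricts on $E'$ to $g(1,v/u)\ne0$. So $\wt(\sigma)=6w-j\mu\ge0$. By
\ref{weights}(a) this proves Theorem~\ref{singular}. \qed

\section{Examples}

\begin{theorem}\label{examples}
Over $(S,o)=(\Aff^2,0)$ there exist:
\begin{enumerate}
\renewcommand\labelenumi{\textup{(\roman{enumi})}}
\item conic bundles as in Theorem~\textup{\ref{main}(ii)} of each index
$m=2,\dots,6$;
\item for each $k\ge1$, a canonical conic bundle on which the least $n$ with a
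good divisor in $|-nK_X|$ is $\min(k+1,6)$, and the least $n$ with an
$n$-complement is $\min(k,6)$;
\item a klt conic bundle without $n$-complements for $n\le12$.
\end{enumerate}
\end{theorem}

We construct the examples over $S^\circ$ and then fill in the central fiber.
The inverse of a rational section $\sigma$ of $-nK$ is a pluricanonical form.
So the number $a(G,\sigma):=a(G,\frac1n\di\sigma)$ does not depend on the
birational model.

\begin{lemma}\label{fill}
Let $Y^\circ\to S^\circ$ be a projective morphism from a normal threefold, with
one-dimensional fibers and general fiber $\PP^1$. Suppose that some
$\sigma\in H^0(Y^\circ,-nK)$ satisfies $a(G,\sigma)>0$ for all divisorial
valuations $G$ having a center on $S$. Then there is a klt conic bundle
$X\to S$, birational to $Y^\circ$ over $S$, with
$H^0(X,-lK)=H^0(Y^\circ,-lK)$ for all $l\ge0$. If $-K_{Y^\circ}$ is relatively
ample, then $X^\circ=Y^\circ$.
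\end{lemma}
\begin{proof}
Take a log resolution $Y$ of a projective closure of $(Y^\circ,\di\sigma)$ over
$S$. Let $N$ be the sum of the prime divisors of $Y$ which are not divisors of
$Y^\circ$. Let $B$ be the sum of $(1-\varepsilon)N$ and the proper transform of
$\frac1n\di\sigma$, where $\varepsilon>0$ is small and rational. Then $(Y,B)$
is klt and $B$ is big over $S$. Also $K_Y+B$ is $\QQ$-linearly equivalent to an
effective divisor with support $N$.

By \cite{BCHM} the pair has a minimal model $(Y',B')$ over $S$. The divisor $N$
is vertical and does not contain the whole preimage of the generic point of any
curve in $S$. By the negativity lemma \cite[Lemma 3.3]{Bi}, the map to $Y'$
contracts exactly the components of $N$. Thus $Y'$ and $Y^\circ$ are isomorphic
in codimension one, and $K_{Y'}+B'\sim_\QQ0$. So $Y'$ is of Fano type over $S$.
Let $X$ be its anticanonical model. It is klt, and it has no divisors mapped to
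points of $S$.
\end{proof}

\subsection{}
For $m=3,4,5,6$ take the following binary forms, and put $a_3=yz\,b$.
$$
\begin{array}{c||c|c|c}
m&a_1&a_2&b\\
\hline
3&0&0&y+z\\
4&y+z&-yz&-(y+z)\\
5&y-z&-yz&-y\\
6&y-z&-z(y+z)&-(y+z)
\end{array}
$$
Consider the surface
$$
\Sigma=\{t^2+a_1st+a_3t=s^3+a_2s^2\}\subset\PP(1,1,2,3).
$$
Over $\CC(z/y)$ this is Tate's normal form of an elliptic curve on which the
point $\tau=(0,-a_3)$ has order $m$ (see \cite{Ku}). The discriminant vanishes
at $y=0$ and at $z=0$, so the Weierstrass equation is minimal everywhere. Hence
$\Sigma$ is a Du Val del Pezzo surface of degree $1$. Let $T\subset\Sigma$ be
the closure of $\tau$. Then $mT=\di\varphi_0$ for a weighted form $\varphi_0$ of
degree $m$.

Let $k=1$, or let $m=6$ and $k\ge1$. Define
$Y^\circ\subset\PP^2\times S^\circ$ by
$$
q=u\,(x^2+a_1v^kx-a_2v^{2k}-uyz)+v^{3k}bx=0 .
$$
On $Y^\circ$ we have the regular section
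$$
p=-\frac{bx}{u}=\frac{x^2+a_1v^kx-a_2v^{2k}-uyz}{v^{3k}}
$$
of $\OOO(2)$. Put $s=v^kp$ and $t=xp$. Multiplying the last equality by
$v^{3k}p^2$, we get the equation of $\Sigma$.

\subsubsection{}
In the variables $x'=x/v^k$, $u'=u/v^{2k}$ we have $q=v^{4k}\Phi$, where
$$
\Phi=u'(x'^2+a_1x'-a_2-u'yz)+bx'.
$$
Since $x'=t/s$ and $u'=-bt/s^2$, the map $(y,z,s,t;v)$ from $Y^\circ$ to
$\Sigma\times\Aff^1$ is birational.

For general $(y,z)$ the curve $\Phi=0$ is a plane cubic of genus one, so it is
smooth. Over $uv\ne0$ every component of a fiber of $Y^\circ$ dominates
$\PP^1_{y:z}$. The fibers over $uv=0$ are reduced. Hence $Y^\circ$ is smooth in
codimension one, and so it is normal. Also $-K_{Y^\circ}=\OOO(1)$.

\subsubsection{}
For fixed $y,z$, both $du'/(\partial\Phi/\partial x')$ and $ds/(2t+a_1s+a_3)$
equal $\pm dx'/(s+a_3x'/s)$. So in the chart $y=1$
$$
\frac{du\wedge dv\wedge dz}{\partial q/\partial x}
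=\pm\frac{ds\wedge dz}{2t+a_1s+a_3}\wedge\frac{dv}{v^k}.
$$
Put $G=\Sigma\times\{0\}$, and let $\varphi(y,z,s,t)$ be a weighted form of
degree $n$. By the last formula, the numbers $a(\cdot,\varphi/v^j)$ are the log
discrepancies of the pair
\begin{equation}\label{product}
\Bigl(\Sigma\times\Aff^1,\ \tfrac1n\di\varphi\times\Aff^1
+\bigl(k-\tfrac jn\bigr)G\Bigr).
\end{equation}
Every valuation with a center on $S$ has a center on $\Sigma\times\Aff^1$.

The prime divisor $\{v=0\}\subset Y^\circ$ dominates $T$, and $s$ vanishes on it
to order $k$. So if $\varphi$ vanishes to order $i$ along $T$, then
$\varphi/v^{ik}$ is regular on $Y^\circ$. In particular
$\sigma_0=\varphi_0/v^{mk}$ is a section of $-mK$. Its boundary in
\eqref{product} is $T\times\Aff^1$.

\begin{lemma}\label{six}
Let $m=6$. Then $(\Sigma,T)$ is plt. For $2\le n\le5$ there is a curve $T_n$
such that $(n-1)T+T_n\in|-nK_\Sigma|$ and
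$(\Sigma,\frac{n-1}nT+\frac1nT_n)$ is klt.
\end{lemma}
\begin{proof}
The discriminant is $z^6(y+z)^3y^2(y+9z)$, and the singular fibers are nodal.
So $\Sigma$ has singular points $A_5$, $A_2$, $A_1$, and they lie on $T$. We
have $T^2=1$. On the minimal resolution $T$ becomes a $(-1)$-curve which meets
each exceptional chain once. If it meets the $i$-th curve over $A_5$, then
$2=\frac{i(6-i)}6+\frac23+\frac12$. Hence $T$ meets an end of each chain, and
$(\Sigma,T)$ is plt.

Let $T_n$ be the closure of $(1-n)\tau$. Then $(n-1)T+T_n\in|-nK_\Sigma|$.
Distinct torsion sections are disjoint, so the pull-back of this divisor to the
minimal resolution has simple normal crossings. Consider a chain
$E_1,\dots,E_{l-1}$ with $T$ meeting $E_1$. Let $\rho\in[0,l-1]$ be the residue
of $n-1$ modulo $l$. By the group law, $T_n$ meets $E_{l-\rho}$, or misses the
chain if $\rho=0$. The multiplicity $c_1$ of the pull-back along $E_1$ is
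therefore
$$
c_1=\frac{(n-1)(l-1)+\rho}{l}\le n-1 .
$$
The multiplicities $c_i$ form a concave sequence, and
$c_2-c_1\le c_1-(n-1)\le0$. So all of them are at most $n-1$.
\end{proof}

\subsection{Proof of Theorem \ref{examples}(i)}
We apply Lemma~\ref{fill} to a product of a power of $\sigma_0$ and general
linear forms in $y,z$. Its boundary in \eqref{product} is
$$
(\theta T+(1-\theta)M)\times\Aff^1+(1-\theta)kG,
$$
where $M$ is an average of general members of $|-K_\Sigma|$, and the rational
number $\theta\in(0,1)$ is at our disposal. This boundary is klt if $k=1$ and
$\theta$ is close to $0$. By Lemma~\ref{six} it is klt if $m=6$ and $\theta$ is
close to $1$. We obtain a klt conic bundle $X$ with $X^\circ=Y^\circ$.

We check that $X$ is canonical. It is so on the Gorenstein part $X^\circ$. Let
$G'$ be a divisor with center in $C$. If $m=6$, then $T\times\Aff^1+G$ is an lc
boundary, so $a(G')\ge a(G',\sigma_0)\ge G'(v)\ge1$. Now let $k=1$. We have
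$a(G)\ge a(G,\sigma_0)=1$. If $G'\ne G$, then for a general linear form
$\ell(y,z)$ the integer $a(G',\ell)$ is positive by \eqref{product}. So again
$a(G')\ge1$.

We have $a(G,y)=a(G,z)=1-k\le0$ and $x=v^kt/s$. So no member of $|-K_X|$ is
good. Hence $X$ is as in Theorem~\ref{main}(ii), and the center of $G$ is $P$.
Apply Proposition~\ref{key} to the valuation $\xi$ with weights $(2k,1)$. Here
$A=2k+1$, $\xi(\alpha)=2k$ and $\xi(\delta)=6k$. The divisor $G$ is the only
one over $\eta$, and its residue degree is $2$. We get $a(G)\le1$. Therefore
$a(G)=a(G,\sigma_0)=1$, and $\sigma_0$ does not vanish at $P$.

So the index $m'$ of $P$ divides $m$. Let $\sigma'$ generate $-m'K_X$ at $P$.
The unit $\sigma'^{\,m/m'}/\sigma_0$ is constant on $G$. Hence $\varphi_0/y^m$
is an $(m/m')$-th power in $\CC(G)=\CC(\Sigma)$. This means that $m'\tau=0$, and
so $m'=m$.

For $m=2$ take two general quadratic forms $Q_1,Q_2$ in $x,y,z$ and put
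$$
X=\{Q_1=u^2p,\ Q_2=v^2p\}\subset\PP(1,1,1,2)\times S .
$$
The only singular point of this conic bundle is the quotient of the cone over a
smooth quartic del Pezzo surface by $(x,y,z,u,v)\mapsto(-x,-y,-z,u,v)$. It has
index $2$. On the crepant blow-up of the vertex the involution has four
isolated fixed points. So the singular point is canonical and crepant. \qed

\subsection{Proof of Theorem \ref{examples}(ii)}
Let $X_k$ be the conic bundle just constructed for $m=6$. By
Theorem~\ref{main}, $|-6K|$ has a good member. Let $n\le5$, and let $\sigma$ be
a section of $-nK$. Then
$$
\ord_G(\di\sigma)=\tfrac16\,G(\sigma^6/\sigma_0^n).
$$
On $X_1$ this number is positive, since $nK$ is not Cartier at $P$. It is an
integer, since $a(G)=1$.

Now $X_k^\circ$ is the base change of $X_1^\circ$ by $v\mapsto v^k$. Under this
base change $\sigma_0$ pulls back to $\sigma_0$, and $G$ has ramification index
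$k$. By flatness, the pull-backs of sections on $X_1^\circ$ generate
$H^0(X_k,-nK)$. Therefore every $F\in|-nK_{X_k}|$ satisfies
$$
\ord_GF\ge k,\qquad a(G,\tfrac1nF)\le1-\tfrac kn .
$$
So an $n$-complement requires $n\ge k$, and a good divisor requires $n>k$.

Conversely, let $2\le n\le5$ and let $\varphi$ define $(n-1)T+T_n$. For the
section $\varphi/v^{(n-1)k}$ the coefficient of $G$ in \eqref{product} is $k/n$.
By Lemma~\ref{six} the pair is lc if $n\ge k$ and klt if $n>k$. For $n=k=1$ a
general linear form in $y,z$ gives a $1$-complement. \qed

\subsection{Proof of Theorem \ref{examples}(iii)}
A general surface of degree $256$ in $\PP(13,35,81,128)$ is a klt del Pezzo
surface with $-K=\OOO(1)$ \cite{JK}. Let $R$ be its minimal resolution. Then
$|-nK_R|=\varnothing$ for $1\le n\le12$. The surface $R$ is rational and is not
$\PP^2$, so it has a fibration $R\to\PP^1$ with general fiber $L\simeq\PP^1$.
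As $R$ is of Fano type, for small $\varepsilon>0$ there is a klt boundary
$\Delta\sim_\QQ-K_R-\varepsilon L$.

Let $\widetilde S$ be the blow-up of $\Aff^2$ at the origin, and put
$Y=R\times_{\PP^1}\widetilde S$. This is the total space of $\OOO_R(-L)$. Let
$G$ be the zero section and $Y^\circ=Y\setminus G$. Then
$$
H^0(Y^\circ,-nK)=\bigoplus_{j\in\ZZ}H^0(R,-nK_R+jL),
$$
and a non-zero section $\sigma$ in the $j$-th summand has $a(G,\sigma)=-j/n$.

A multiple of $\Delta$ defines a section whose boundary on $Y$ is the sum of
$(1-\varepsilon)G$ and the pull-back of $\Delta$. This boundary is klt, so
Lemma~\ref{fill} gives a klt conic bundle $X$. For $n\le12$ the summands with
$j\le0$ vanish. Hence $a(G,\frac1nF)<0$ for every $F\in|-nK_X|$. \qed

\end{document}
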